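\documentclass[11pt]{article}

\usepackage[hidelinks]{hyperref}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\res}{res}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}

\title{\bf Isotropic Position and the Monodromy of Hyperplane Arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be the Milnor fiber of a complex hyperplane arrangement of rank at least three. We prove that every eigenvalue of the monodromy on $H^1(F,\C)$ has order at most $5$. The order is at most $4$ if the arrangement is real, and the monodromy is trivial if the rank is at least six. As a consequence we prove the conjecture of Salvetti and Serventi that the monodromy is trivial whenever the graph of double points is connected. We also obtain the vanishing conjectured by Papadima and Suciu for every prime power except $5$, where the non-real case remains open.

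The proof compares two inequalities. The Hodge index theorem shows that a nontrivial eigenvalue forces many linear dependencies among the hyperplanes. The change of basis used by Dvir and Hu \cite{DH16} for Sylvester-Gallai arrangements of subspaces shows that there cannot be so many.
\end{abstract}

\section{Introduction}

Let $f_1,\ldots,f_n$ be pairwise non-proportional linear forms spanning the dual of $\C^r$. Their zero sets form a hyperplane arrangement of {\em rank} $r$, whose {\em Milnor fiber} is the variety $F=\{f_1f_2\cdots f_n=1\}$. Multiplication by $\exp(2\pi\sqrt{-1}/n)$ preserves $F$, and the induced operator on $H^1(F,\C)$ is called the {\em monodromy}. We write $e_k$ for the multiplicity of a primitive $k$-th root of unity as an eigenvalue of this operator. One always has $e_1=n-1$, and $e_k=0$ unless $k$ divides $n$. It is a long-standing problem to determine the other $e_k$ from the linear dependencies among the forms. See \cite{Dim17,PS17} for its history.

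By a {\em flat} we will mean a maximal set $X\subseteq[n]$ whose forms span a two-dimensional space. When $r=3$ the arrangement consists of lines in the projective plane, and a flat is the set of lines through an intersection point. Libgober \cite{Lib02} showed that if $e_k\neq0$ with $k\geq2$, then every index lies in a flat whose size is at least three and divisible by $k$. For a prime power $k=p^s$ there is also a combinatorial upper bound $e_k\leq\beta_p$ \cite{CO00,PS10}, recalled in Section~\ref{sec:reduction}. Neither result limits $k$ by itself. Yet in rank at least three only the orders $2$, $3$ and $4$ have been observed.

Papadima and Suciu \cite{PS17} conjectured that in rank at least three $e_{p^s}=0$ for all other prime powers. (They also proposed formulas for $e_2,e_3,e_4$. The one for $e_2$ was disproved by Yoshinaga \cite{Yos20}.) Orders that are not prime powers, starting with $6$, are not covered by the bound $\beta_p$. They are the obstacle to a second conjecture, due to Salvetti and Serventi \cite{SS17}. Let the {\em graph of double points} have vertex set $[n]$ and the flats of size two as edges. The conjecture states that the monodromy is trivial if this graph is connected. Special cases were proved in \cite{Bai14,SS17}.

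The standard examples of nontrivial monodromy come from pencils of hypersurfaces, and for pencils the following is known.

\begin{theorem}[\cite{PY08}] \label{thm:py}
Suppose that a pencil of hypersurfaces in $\PP^{r-1}$ with irreducible general member has $q\geq3$ members that are unions of hyperplanes, and that these hyperplanes have rank $r\geq3$. Then $q\leq5$ and $r\leq5$, and $q=3$ if $r\geq4$.
\end{theorem}

(Yuzvinsky \cite{Yuz09} later excluded $q=5$.) An eigenvector of the monodromy is not known to come from such a pencil in general. To our knowledge, no absolute bound was known on the order of an eigenvalue, or on the rank of an arrangement with nontrivial monodromy. Our main theorem gives both bounds, with no assumption on the arrangement.

\begin{theorem} \label{thm:milnor}
Let $r\geq3$ and suppose that $e_k\neq0$ for some $k\geq2$. Put $q=k$ if $k\geq3$, and $q=4$ if $k=2$. Then
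$$\frac1r+\frac1q\geq\frac12+\frac1n.$$
In particular $k\leq5$ and $r\leq5$, and $k=3$ if $r\geq4$.
\end{theorem}

Since $2,3,4,5$ are prime powers, this settles the conjecture of Salvetti and Serventi. Their affine formulation leaves the line at infinity out of the graph, so we allow one vertex to be removed.

\begin{corollary} \label{cor:ss}
Let $r\geq3$. If the graph of double points is connected, or becomes connected when one vertex is removed, then the monodromy is the identity on $H^1(F,\C)$.
\end{corollary}

For real arrangements we obtain the full vanishing conjectured by Papadima and Suciu, and also the vanishing for all orders that are not prime powers.

\begin{corollary} \label{cor:real}
If $r\geq3$ and the forms have real coefficients, then $e_k=0$ for all $k\geq5$.
\end{corollary}

The assumption $r\geq3$ cannot be dropped, since in rank two $e_k=n-2$ for every divisor $k>1$ of $n$.

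The pairs $(r,q)$ allowed by Theorem~\ref{thm:milnor} are the Schl\"afli symbols of the five Platonic solids, and the inequality says that $n$ is at least the number of edges of the solid. Three of the five cases occur with equality (see \cite{PS17}). The six forms $x_a-x_b$, $1\leq a<b\leq4$, have rank $3$ and $e_3=1$. The twelve forms $x_a\pm x_b$ have rank $4$ and $e_3=1$. The twelve lines of the Hesse arrangement have rank $3$ and $e_2=e_4=2$. The other two cases are order $5$ in rank $3$ and order $3$ in rank $5$. Each needs $n\geq30$. We know no example of either and have not been able to exclude them. Thus the vanishing conjecture of Papadima and Suciu remains open for the single value $p^s=5$, for arrangements that are not real.

\subparagraph{Overview of the proof:}
Suppose that $e_k\neq0$, and call a flat resonant if its size is at least three and divisible by $k$. We bound the sum of $|X|^2$ over the resonant flats from both sides.

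The lower bound is $n^2$. A nontrivial eigenvector gives a holomorphic $1$-form on a cyclic cover of a blown-up plane. This form vanishes along every curve fixed by a nontrivial deck transformation. The Hodge index theorem then shows that the lines of the arrangement, with only the resonant points blown up, form a divisor of non-positive self-intersection. That self-intersection is $n^2-\sum|X|^2$.

The upper bound is easy if the forms are unit vectors in isotropic position. The squared absolute values of all their inner products then add up to $n^2/r$. The $t$ vectors of a flat lie in a plane, so the pairs of distinct vectors in the flat contribute at least $t^2/2-t$. For $t\geq q$ this is at least $(1/2-1/q)t^2$. Comparing with the lower bound gives the theorem.

To reach this position we follow the strategy of Dvir and Hu \cite{DH16}. Either a change of basis makes the vectors nearly isotropic, or some subspace contains too many of them, and then one passes to the quotient and repeats. Here we cannot afford any loss in the second case, because the constant decides whether order $6$ is excluded. We therefore keep the forms of the crowded subspace and give them smaller weights. This is possible because the lower bound holds for all choices of weights.

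The change of basis comes from the following extension to subspaces of a theorem of Barthe \cite{Bar98} (see also Forster \cite{For02}). We will apply it to complex lines, regarded as real planes.

\begin{definition}[basis set]
Given subspaces $V_1,\ldots,V_m\subseteq\R^\ell$, a set $B\subseteq[m]$ is a {\em basis set} if $\R^\ell=\bigoplus_{a\in B}V_a$.
\end{definition}

\begin{theorem}[\cite{DH16}] \label{thm:dh}
Let $V_1,\ldots,V_m$ span $\R^\ell$, and let $p\in\R^m$ be a convex combination of indicator vectors of basis sets. For every $\varepsilon>0$ there is an invertible linear map $M$ of $\R^\ell$ such that $\sum_ap_a\Proj_{M(V_a)}$ is within $\varepsilon$ of the identity in spectral norm. Here $\Proj$ denotes orthogonal projection.
\end{theorem}

\subparagraph{Connection to Sylvester-Gallai theorems.}
If the forms are viewed as points of a projective space, the flats are the lines that they span. Our lower bound says that a nontrivial eigenvalue makes these points resemble a Sylvester-Gallai configuration. Such configurations have bounded dimension by Kelly's theorem \cite{Kel86} and its quantitative versions \cite{DSW14}. Recent sharp results of this kind appear in \cite{KL26}.

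When no subspace is crowded, our upper bound is not new. In rank three it is Langer's inequality \cite{Lan03}. In general rank it is due to de Borbon and Panov \cite{dBP24}, who later gave a proof through balanced frames \cite{dBP25} that is essentially the computation in Section~\ref{sec:special}. We give a full proof because we need a weighted form that applies to every arrangement. The quadratic form in the lower bound is the one that Libgober and Yuzvinsky \cite{LY00} used to describe resonance varieties, and the tools of Section~\ref{sec:hodge} are classical. What we add is the weighted comparison of the two bounds, for an arbitrary twisted cohomology class.

\subparagraph{Organization.}
Section~\ref{sec:reduction} derives Theorem~\ref{thm:milnor} and Corollary~\ref{cor:ss} from a statement about all rank one local systems, Theorem~\ref{thm:main}. Section~\ref{sec:hodge} proves the lower bound and Corollary~\ref{cor:real}. Section~\ref{sec:main} proves the upper bound and completes the proof of Theorem~\ref{thm:main}.

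\section{Reduction to rank one local systems} \label{sec:reduction}

From now on $r\geq3$. Let $U\subset\PP^{r-1}$ be the complement of the hyperplanes. Its first homology is generated by the meridians of the $n$ hyperplanes, subject to the single relation that their sum is zero. A character $\chi:\pi_1(U)\to\C^*$ is therefore the same as a list $(\chi_1,\ldots,\chi_n)$ of nonzero numbers with product $1$. We write $H^1(U,\chi)$ for the cohomology of the corresponding local system.

\begin{definition}[full support, resonant flat]
A character $\chi$ has {\em full support} if $\chi_i\neq1$ for all $i\in[n]$. A flat $X$ is {\em resonant} for $\chi$ if $|X|\geq3$ and $\prod_{i\in X}\chi_i=1$.
\end{definition}

The next lemma lets us work with characters of finite order. It is not needed for the Milnor fiber, where the characters already have finite order.

\begin{lemma} \label{lem:torsion}
Suppose that $\chi$ has full support and $H^1(U,\chi)\neq0$. Then there is a character $\chi'$ of finite order with the same two properties, such that every flat resonant for $\chi'$ is resonant for $\chi$.
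\end{lemma}

\begin{proof}
The characters with nonzero $H^1$ form a finite union of translates of subtori by torsion points \cite{BW15}. Let $T$ be one such translate containing $\chi$. The torsion points are Zariski dense in $T$. Consider the conditions $\chi'_i\neq1$ for all $i$, and $\prod_{i\in X}\chi'_i\neq1$ for all flats $X$ of size at least three that are not resonant for $\chi$. They define a Zariski open subset of $T$ containing $\chi$, and any torsion point of this subset will do.
\end{proof}

Our general result is the following.

\begin{theorem} \label{thm:main}
Suppose that $\chi$ has full support and $H^1(U,\chi)\neq0$. Then $\chi$ has a resonant flat. If all resonant flats have size at least $q$, where $q\geq3$, then
$$\frac1r+\frac1q\geq\frac12+\frac1n.$$
In particular, if $r\geq6$ then $H^1(U,\chi)=0$ for every character of full support.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:milnor} using Theorem~\ref{thm:main}]
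The map $F\to U$ is a cyclic cover of degree $n$. For a primitive $k$-th root of unity $\lambda$ with $k\mid n$, it gives $e_k=\dim H^1(U,\chi)$, where $\chi=(\lambda,\ldots,\lambda)$ \cite{CS95}. This character has full support since $k\geq2$. The size of a resonant flat is a multiple of $k$ and at least three, hence at least $q$. Theorem~\ref{thm:main} gives the inequality. It implies $(r-2)(q-2)<4$, from which the remaining assertions follow.
\end{proof}

We now recall the bound for prime powers. For a prime $p$, let $Z_p$ be the space of vectors $\eta\in\F_p^n$ such that, for every flat $X$,
\begin{enumerate}
\item $\sum_{i\in X}\eta_i=0$ if $p$ divides $|X|$, and
\item $\eta$ is constant on $X$ otherwise.
\end{enumerate}
This space contains the constant vectors. Put $\beta_p=\dim Z_p-1$. Then $e_{p^s}\leq\beta_p$ for all $s\geq1$ (\cite{CO00,PS10}; see \cite{PS17} for this description of $\beta_p$).

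\begin{proof}[Proof of Corollary~\ref{cor:ss}]
Suppose that $e_k\neq0$ for some $k\geq2$. By Theorem~\ref{thm:milnor}, $k$ is a power of a prime $p$, so $Z_p$ contains a non-constant vector $\eta$. On a flat of size two, either condition says that the two entries of $\eta$ are equal. Hence $\eta$ is constant outside one index $i_0$. After subtracting a constant vector we may assume that $\eta$ vanishes outside $i_0$. Either condition, applied to any flat containing $i_0$, now gives $\eta_{i_0}=0$, a contradiction. So $1$ is the only eigenvalue. The monodromy has finite order, so it is the identity.
\end{proof}

\section{An inequality for resonant flats} \label{sec:hodge}

For $w\in\R^n$ and $X\subseteq[n]$ we write $w(X)=\sum_{i\in X}w_i$. The first three subsections prove the following theorem, and the fourth applies it to real arrangements.

\begin{theorem} \label{thm:hodge}
Let $\chi$ be a character of finite order and full support with $H^1(U,\chi)\neq0$. Then for every $w\in\R^n$,
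$$w([n])^2\leq\sum_{X\text{ resonant}}w(X)^2.$$
\end{theorem}

\subsection{The cyclic cover and basic properties}

Intersect the arrangement with a general plane in $\PP^{r-1}$. This gives $n$ distinct lines, whose intersection points correspond to the flats. By the Zariski-Lefschetz theorem \cite{HL73}, the fundamental group of the complement and its meridians are unchanged, and so $H^1(U,\chi)$ is unchanged. In the rest of the proof, $U$ denotes the complement of these lines in $\PP^2$.

Let $Y$ be the blow-up of $\PP^2$ at the points corresponding to flats of size at least three. Then $D=Y\setminus U$ is a divisor with normal crossings. Its components are the proper transforms $L_1,\ldots,L_n$ of the lines and the exceptional curves $E_X$ for $|X|\geq3$. For a component $B$ of $D$, let $\chi(B)$ be the value of $\chi$ on a meridian of $B$. Thus
$$\chi(L_i)=\chi_i,\qquad\chi(E_X)=\prod_{i\in X}\chi_i.$$
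We say that $B$ is {\em ramified} if $\chi(B)\neq1$. The only unramified components are the curves $E_X$ with $X$ resonant.

Let $G\subset\C^*$ be the image of $\chi$, a finite cyclic group, and let $\widetilde U\to U$ be the cover with deck group $G$ defined by $\chi$. It extends to a finite map from a normal projective surface onto $Y$. The singularities of that surface lie over the crossings of $D$ and are of Hirzebruch-Jung type \cite[Section III.5]{BHPV04}. Let $S$ be its minimal resolution. The group $G$ acts on $S$, and we have a $G$-invariant map $\pi:S\to Y$ of degree $|G|$.

Each irreducible component of $S\setminus\widetilde U$ either maps onto a component of $D$ or is contracted by the resolution. We call curves of the second kind {\em contracted}. They are rational, and their intersection matrix is negative definite.

\begin{lemma} \label{lem:stabilizer}
Let $C\subset S$ be an irreducible curve that maps onto a component $B$ of $D$.
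\begin{enumerate}
\item If $B$ is ramified, some $g\neq1$ in $G$ fixes every point of $C$.
\item If $B$ is unramified, some $g\neq1$ in $G$ maps $C$ to itself.
\end{enumerate}
\end{lemma}

\begin{proof}
Near a general point of $C$ the map $\pi$ has the form $(u,v)\mapsto(u^m,v)$, where $m$ is the order of $\chi(B)$. The element $\chi(B)\in G$ acts there by multiplying $u$ by a root of unity. This proves the first part.

For the second part, write $B=E_X$ and let $E^\circ$ be $E_X$ with its points on the curves $L_i$ removed. The map $\pi$ is an unramified cover over $U\cup E^\circ$, and $C\cap\pi^{-1}(E^\circ)$ is a connected component of $\pi^{-1}(E^\circ)$. Fix $i\in X$. A small loop in $E^\circ$ around $E_X\cap L_i$ is a meridian of $L_i$. A lift of this loop that starts in $C$ stays in $C$, and its endpoints differ by the deck transformation $\chi_i^{\pm1}$. Hence $\chi_i$ maps $C$ to itself, and $\chi_i\neq1$ by full support.
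\end{proof}

\subsection{Finding a holomorphic form}

\begin{lemma} \label{lem:form}
There is a nonzero holomorphic $1$-form $\omega$ on $S$ whose restriction vanishes on every contracted curve and on every curve that maps onto a ramified component of $D$.
\end{lemma}

\begin{proof}
The space $H^1(U,\chi)$ is an eigenspace of $G$ in $H^1(\widetilde U,\C)$, for a character $\psi$ that is the inclusion $G\subset\C^*$ or its inverse. So there is a class $\xi\neq0$ with $g^*\xi=\psi(g)\xi$ for all $g\in G$, and $\psi(g)\neq1$ for $g\neq1$.

We first extend $\xi$ to $S$. The cohomology sequence of the pair $(S,\widetilde U)$ is
$$0\longrightarrow H^1(S,\C)\longrightarrow H^1(\widetilde U,\C)\xrightarrow{\ \res\ }\bigoplus_C\C\longrightarrow H^2(S,\C).$$
Here $C$ runs over the irreducible components of $S\setminus\widetilde U$, and the last map sends the generator indexed by $C$ to the class $[C]$. The sequence is $G$-equivariant, with $G$ permuting the summands. If $g\neq1$ maps $C$ to itself, then $\res_C\xi=\res_C(g^*\xi)=\psi(g)\res_C\xi$, so $\res_C\xi=0$. By Lemma~\ref{lem:stabilizer}, only contracted curves can carry a nonzero residue. By exactness $\sum_C(\res_C\xi)[C]=0$. The classes of the contracted curves are linearly independent, because their intersection matrix is nonsingular. Hence all residues vanish and $\xi\in H^1(S,\C)$.

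The Hodge decomposition is $G$-equivariant. So $\xi$ is the class of $\omega_1+\overline{\omega_2}$, where $\omega_1,\omega_2$ are holomorphic forms with $g^*\omega_1=\psi(g)\omega_1$ and $g^*\omega_2=\psi(g)^{-1}\omega_2$. Let $\omega$ be one of the two that is nonzero. It restricts to zero on contracted curves, since they are rational. If $C$ maps onto a ramified component, take $g\neq1$ fixing $C$ pointwise. Then $\omega|_C=(g^*\omega)|_C=\psi(g)^{\pm1}\omega|_C$, so $\omega|_C=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hodge}}

Let $\alpha\in H^{1,1}(S,\R)$ be the class of $\sqrt{-1}\,\omega\wedge\overline\omega$. It is nonzero because its product with a K\"ahler class is positive. Also $\alpha^2=0$, because $\omega\wedge\omega=0$. Consider the real divisor on $Y$ given by
$$\Delta=\sum_{i=1}^nw_iL_i+\sum_{\substack{|X|\geq3\\X\text{ not resonant}}}w(X)E_X.$$
All its components are ramified. So $\pi^*\Delta$ is supported on the curves of Lemma~\ref{lem:form}, and $\alpha\cdot\pi^*\Delta=0$.

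By the Hodge index theorem, the orthogonal complement in $H^{1,1}(S,\R)$ of a class with positive square is negative definite. The orthogonal complement of $\pi^*\Delta$ contains the nonzero class $\alpha$ of square zero. Therefore
$$|G|\cdot\Delta^2=(\pi^*\Delta)^2\leq0.$$

Let $h$ be the pullback to $Y$ of the class of a line. The class of $L_i$ is $h-\sum E_X$, where the sum is over the flats of size at least three containing $i$. Hence the class of $\Delta$ is
$$w([n])\,h-\sum_{X\text{ resonant}}w(X)E_X.$$
The classes $h$ and $E_X$ are pairwise orthogonal, with $h^2=1$ and $E_X^2=-1$. So $\Delta^2\leq0$ is the claimed inequality. \hfill$\Box$

\subsection{Real arrangements}

Let $t_j$ be the number of flats of size $j$. We use the inequality of Shnurnikov \cite{Shn16}: if $n$ lines in the real projective plane satisfy $t_n=t_{n-1}=t_{n-2}=0$, then
\begin{equation} \label{eqn:shn}
2t_2+3t_3\geq16+\sum_{j\geq4}(4j-15)t_j.
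\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:real}]
By Theorem~\ref{thm:milnor} it suffices to exclude $e_5\neq0$, in which case $r=3$ and $5\mid n$. Apply Theorem~\ref{thm:hodge} to the constant character of order $5$, with all weights equal to $1$. This gives
\begin{equation} \label{eqn:five}
n^2\leq\sum_{5\mid j}j^2t_j.
\end{equation}
We have $t_n=0$ since the rank is three. Suppose that some flat has size $n-1$ or $n-2$. Its size is not divisible by $5$, and every other flat has size at most three. This contradicts (\ref{eqn:five}), so (\ref{eqn:shn}) applies. Every pair of indices lies in exactly one flat, and therefore
$$n(n-1)=\sum_jj(j-1)t_j\geq2t_2+3t_3+\sum_{j\geq4}j(j-1)t_j\geq\sum_{j\geq4}(j^2+3j-15)t_j\geq\sum_{j\geq5}j^2t_j.$$
This again contradicts (\ref{eqn:five}).
\end{proof}

\section{Proof of the main theorem} \label{sec:main}

The remaining ingredient is a statement about the forms alone.

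\begin{theorem} \label{thm:weights}
There are positive weights $w_1,\ldots,w_n$ with $w([n])=r$ such that
$$\sum_{X\text{ a flat}}\Big(\frac12-\frac1{|X|}\Big)w(X)^2\leq r-\sum_{i=1}^nw_i^2.$$
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} using Theorem~\ref{thm:weights}]
By Lemma~\ref{lem:torsion} we may assume that $\chi$ has finite order. Take the weights of Theorem~\ref{thm:weights}. Theorem~\ref{thm:hodge} gives $r^2\leq\sum_{X\text{ resonant}}w(X)^2$, so a resonant flat exists. Every flat has size at least two, so all terms of the sum in Theorem~\ref{thm:weights} are non-negative. Keeping only the resonant ones, and using $\sum_iw_i^2\geq r^2/n$, we get
$$\Big(\frac12-\frac1q\Big)r^2\leq\sum_{X\text{ resonant}}\Big(\frac12-\frac1{|X|}\Big)w(X)^2\leq r-\frac{r^2}n.$$
Dividing by $r^2$ proves the inequality. We may always take $q=3$, which gives $r\leq5$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:weights} -- a special case} \label{sec:special}

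We first treat lists of vectors with no crowded subspace. Proportional vectors are allowed here, because they will appear in quotients.

\begin{definition}[balanced]
A list of $m$ nonzero vectors in $\C^s$ is {\em balanced} if, for every $u$, each subspace of dimension $u$ contains at most $um/s$ of them.
\end{definition}

\begin{lemma} \label{lem:balanced}
Let $v_1,\ldots,v_m\in\C^s$ be balanced. Let $\mathcal T$ be a family of subsets of $[m]$, any two of which share at most one element. Suppose that for each $T\in\mathcal T$ the vectors indexed by $T$ span a space of dimension at most $d_T$, where $d_T\geq1$. Then
$$\sum_{T\in\mathcal T}\Big(\frac{|T|^2}{d_T}-|T|\Big)\leq\frac{m^2}s-m.$$
\end{lemma}

\begin{proof}
A balanced list spans $\C^s$. Let $p\in\R^m$ have all entries equal to $s/m$. The entries of $p$ add up to $s$, and their sum over any set of indices is at most the rank of the corresponding vectors. By Edmonds' description of the base polytope of a matroid \cite{Edm70}, $p$ is a convex combination of indicator vectors of bases.

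Regard $V_a=\C v_a$ as a real plane in $\R^{2s}$. The bases are exactly the basis sets of $V_1,\ldots,V_m$. Fix $\varepsilon>0$, take the map $M$ from Theorem~\ref{thm:dh}, and put $P_a=\Proj_{M(V_a)}$. The $2s$ eigenvalues of $\sum_aP_a$ lie between $0$ and $(1+\varepsilon)m/s$. Since $\tr(P_a^2)=2$ for every $a$,
\begin{equation} \label{eqn:global}
\sum_{a\neq b}\tr(P_aP_b)=\tr\Big(\Big(\sum_aP_a\Big)^2\Big)-2m\leq2(1+\varepsilon)^2\frac{m^2}s-2m.
\end{equation}

For $T\in\mathcal T$, the symmetric matrix $\sum_{a\in T}P_a$ has trace $2|T|$ and rank at most $2d_T$. By the Cauchy-Schwarz inequality, the trace of its square is at least $(2|T|)^2/(2d_T)$. Hence
\begin{equation} \label{eqn:local}
\sum_{\substack{a,b\in T\\a\neq b}}\tr(P_aP_b)\geq\frac{2|T|^2}{d_T}-2|T|.
\end{equation}
Every term $\tr(P_aP_b)$ is non-negative, and every pair $a\neq b$ lies in at most one set $T$. So the left side of (\ref{eqn:global}) is at least the sum over $T$ of the left sides of (\ref{eqn:local}). Divide by two and let $\varepsilon$ tend to zero.
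\end{proof}

If the forms themselves are balanced, apply the lemma to the family of all flats with $d_T=2$. Multiplying by $(r/n)^2$ gives Theorem~\ref{thm:weights} with all weights equal to $r/n$.

\subsection{Proof of Theorem~\ref{thm:weights} -- general case}

We split the forms into balanced layers by the usual Harder-Narasimhan construction. Let $W_0=\{0\}$. As long as $W_{j-1}$ is not the whole space of linear forms, choose a subspace $W_j\supsetneq W_{j-1}$ that maximizes the ratio $n_j/r_j$, where
$$A_j=\{i:f_i\in W_j\setminus W_{j-1}\},\qquad n_j=|A_j|,\qquad r_j=\dim W_j-\dim W_{j-1}.$$
The forms span the whole space, so $n_j\geq1$. The layers $A_j$ partition $[n]$, and $\sum_jr_j=r$. Put $\theta_j=r_j/n_j$, and give every index $i\in A_j$ the weight $w_i=\theta_j$. Then $w([n])=r$.

\begin{lemma} \label{lem:layers}
The images in $W_j/W_{j-1}$ of the forms indexed by $A_j$ are balanced. Moreover, $\theta_1\leq\theta_2\leq\cdots$.
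\end{lemma}

\begin{proof}
The images are nonzero. If a subspace of dimension $u$ contained more than $un_j/r_j$ of them, its preimage would give a larger ratio than $W_j$. Also, $W_{j+1}$ was a possible choice at step $j$, so $(n_j+n_{j+1})/(r_j+r_{j+1})\leq n_j/r_j$. This gives $n_{j+1}/r_{j+1}\leq n_j/r_j$.
\end{proof}

Define the {\em level} of a flat $X$ to be the largest $j$ for which $X$ meets $A_j$.

\begin{lemma} \label{lem:level}
For every $j$,
$$\sum_{X\text{ of level }j}\Big(\frac{|X|^2}2-|X|\Big)\leq\frac{n_j^2}{r_j}-n_j.$$
\end{lemma}

\begin{proof}
Let $X$ be a flat of level $j$ and size $t$, and put $T=X\cap A_j$. All forms of $X$ lie in $W_j$. Any two of them span the rest, so at most one lies in $W_{j-1}$. There are two cases.
\begin{itemize}
\item No form of $X$ lies in $W_{j-1}$. Then $|T|=t$, and the images of these forms in $W_j/W_{j-1}$ span a space of dimension at most $d_T=2$. Here $|T|^2/d_T-|T|=t^2/2-t$.
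\item One form of $X$ lies in $W_{j-1}$. Then $|T|=t-1$, and the images of the other forms span a space of dimension $d_T=1$. Since $t\geq2$, we have $|T|^2/d_T-|T|=(t-1)(t-2)\geq t^2/2-t$.
\end{itemize}
Two flats share at most one index, so the same is true of their sets $T$. Now apply Lemma~\ref{lem:balanced} to the balanced list given by Lemma~\ref{lem:layers}.
\end{proof}

If $X$ has level $j$, then $w(X)\leq|X|\theta_j$ by Lemma~\ref{lem:layers}. Multiply the inequality of Lemma~\ref{lem:level} by $\theta_j^2$ to obtain
$$\sum_{X\text{ of level }j}\Big(\frac12-\frac1{|X|}\Big)w(X)^2\leq\theta_j^2\sum_{X\text{ of level }j}\Big(\frac{|X|^2}2-|X|\Big)\leq r_j-n_j\theta_j^2.$$
The sum of the right sides over all $j$ is $r-\sum_iw_i^2$. This proves Theorem~\ref{thm:weights}, and with it Theorems~\ref{thm:main} and~\ref{thm:milnor}. \hfill$\Box$

\end{document}
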